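\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainThm}{Theorem}
\newtheorem{MainLem}[MainThm]{Lemma}
\newtheorem{MainProp}[MainThm]{Proposition}
\newtheorem*{CiteThm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rad}{rad}

\title{A sharp volume bound for balls in Hilbert geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a proper convex domain of $\RP^n$, endowed with its Hilbert distance and with the volume form of its Blaschke metric. We show that every ball of $\Omega$ has volume at most that of a ball of the same radius in hyperbolic space, and that equality for a single ball forces $\Omega$ to be an ellipsoid. This is the optimal form of the estimate by which Tholozan bounded the volume entropy by $n-1$.

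We then examine the role of the volume form. The bound remains true for the Holmes--Thompson volume of the Funk metric. Already in the plane, it is false for the Holmes--Thompson and Busemann volumes of the Hilbert metric.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A \emph{proper convex domain} $\Omega$ of $\RP^n$ is an open set which is convex and bounded in some affine chart. We always assume $n\geq 2$. Such a domain carries the Hilbert distance $d^H$, defined by cross-ratios. It also carries the Blaschke metric, a Riemannian metric coming from the hyperbolic affine sphere asymptotic to the cone over $\Omega$. We write $d^B$ and $\Vol^B$ for the distance and volume of the Blaschke metric, and $B^H(o,R)$ for the closed Hilbert ball of centre $o$ and radius $R$.

When $\Omega$ is an ellipsoid, both metrics are the hyperbolic one, and balls of radius $R$ have volume
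\[V_n(R)=n\omega_n\int_0^R\sinh^{n-1}r\,dr~,\]
where $\omega_n$ is the volume of the Euclidean unit ball. Tholozan \cite{Tho} proved that no Hilbert geometry has a larger exponential growth rate than $V_n$. We prove here that $V_n$ itself is an upper bound, at every radius.

\subsection{A comparison lemma}

The main step is an estimate for the Monge--Amp\`ere equation that governs affine spheres.

\begin{CiteThm}[Cheng--Yau, \cite{CY}]
Let $L\subset\R^n$ be a bounded convex domain. There is a unique continuous concave function $w$ on $\overline L$, smooth and positive in $L$, such that
\begin{equation}\label{eq:MA}
\det(-D^2w)=w^{-n-2}\ \text{ in }L~,\qquad w=0\ \text{ on }\partial L~.
\end{equation}
\end{CiteThm}

For the unit ball, $w(\xi)=\sqrt{1-|\xi|^2}$. Denote by $|K|$ the Lebesgue measure of a set $K$ and by $K^\circ$ its polar. We measure the size of $L$ by
\[\rad(L)=\max_{z\in \operatorname{int} L}\left(\frac{\omega_n}{|(L-z)^\circ|}\right)^{1/n}~.\]
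When $L$ is a ball, this is its radius.

\begin{MainLem}\label{l:main}
Assume $\rad(L)=1$. Then $w\leq 1$ and, for all $s\in(0,1)$,
\[\big|\nabla w(\{w\geq s\})\big|\leq\omega_n\,(s^{-2}-1)^{n/2}~.\]
If equality holds for all $s\in(0,1)$, then $L$ is an ellipsoid.
\end{MainLem}

The idea of comparing a Monge--Amp\`ere solution with a radial one, by applying a geometric inequality to each level set, goes back to Talenti \cite{Tal}. Affine inequalities were used for this purpose by Brandolini, Nitsch and Trombetti \cite{BNT}. Our proof is of this kind and relies on the Blaschke--Santal\'o inequality.

\subsection{Volume of Hilbert balls}

The conjecture that the volume entropy of $\Omega$ is at most $n-1$ originates in work of Colbois and Verovic \cite{CV}. Tholozan settled it by proving $d^B<d^H+1$ and applying Bishop's theorem to the Blaschke metric. His argument gives the following estimate.

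\begin{CiteThm}[Tholozan, \cite{Tho}]
For all $o\in\Omega$ and $R>0$,
\[\Vol^B\big(B^H(o,R)\big)\leq V_n(R+1)~.\]
\end{CiteThm}

Hildebrand \cite{Hil} lowered the additive constant from $1$ to $\log 2$. The resulting bound exceeds $V_n(R)$ by a factor which tends to $2^{n-1}$ as $R\to\infty$ and is unbounded as $R\to0$. Vernicos and Walsh \cite{VW} gave another proof of the entropy bound.

Sharp constants have been obtained in the limit $R\to\infty$. For $\mathcal C^{1,1}$ domains, Berck, Bernig and Vernicos \cite{BBV} expressed the leading coefficient of the volume as a centro-projective area, and Vernicos and Yang \cite{VY} showed that ellipsoids maximize this area.

Our main theorem is sharp at each radius. It assumes nothing about the boundary or the centre.

\begin{MainThm}\label{t:main}
Let $\Omega$ be a proper convex domain of $\RP^n$. For all $o\in\Omega$ and $R>0$,
\[\Vol^B\big(B^H(o,R)\big)\leq V_n(R)~.\]
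Equality holds for some pair $(o,R)$ if and only if $\Omega$ is an ellipsoid.
\end{MainThm}

\begin{rmk}
The inequality $d^B\leq d^H$ fails for the square \cite{Tho}. A Hilbert ball therefore need not lie in the Blaschke ball with the same centre and radius, and theorem \ref{t:main} cannot be reached by improving the comparison of distances. We will use neither that comparison nor any curvature bound.
\end{rmk}

\begin{rmk}
The equality case has no counterpart for the entropy, which equals $n-1$ for every $\mathcal C^{1,1}$ domain \cite{BBV}.
\end{rmk}

\subsection{Other volume forms}

In an affine chart where $\Omega$ is bounded, set
\[\Omega^p=(\Omega-p)^\circ\qquad\text{and}\qquad D_p=\tfrac12(\Omega^p-\Omega^p)~.\]
These are the cotangent unit balls at $p$ of the Funk and Hilbert metrics. They define three projectively invariant measures:
\[d\Vol^F=\frac{|\Omega^p|}{\omega_n}\,dp~,\qquad d\Vol^{HT}=\frac{|D_p|}{\omega_n}\,dp~,\qquad d\Vol^{Bus}=\frac{\omega_n}{|D_p^\circ|}\,dp~.\]
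The last two are the Holmes--Thompson and Busemann volumes of the Hilbert metric. The first is the Holmes--Thompson volume of the Funk metric. Faifman \cite{Fai} established its invariance. He also proved the bound $\Vol^F(B^H(0,R))\leq V_n(R)$ for unconditional domains, whose Funk balls about $0$ are Hilbert balls. The next statement shows that theorem \ref{t:main} is stronger.

\begin{MainProp}\label{p:Funk}
On every proper convex domain, $\Vol^F\leq\Vol^B$. In particular, theorem \ref{t:main} also holds for $\Vol^F$.
\end{MainProp}

The two measures can be far apart. For a simplex, their ratio is $n!\,\omega_n(n+1)^{-(n+1)/2}$, which grows exponentially with $n$.

One would naturally expect theorem \ref{t:main} to hold for $\Vol^{HT}$ as well. Its limit as $R\to0$ is then the Blaschke--Santal\'o inequality, and its limit as $R\to\infty$ is the inequality of Vernicos and Yang. It nevertheless fails in between.

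\begin{MainThm}\label{t:counter}
Let $\cosh R=3/2$. There are smooth, centrally symmetric convex domains of $\R^2$, arbitrarily close to the unit disc, for which
\[\Vol^{Bus}\big(B^H(0,R)\big)\geq\Vol^{HT}\big(B^H(0,R)\big)>V_2(R)~.\]
\end{MainThm}

We do not settle whether the bound for $\Vol^{HT}$ also fails when $n\geq3$.

\subsection{Content of the article}

Section \ref{s:prelim} expresses Hilbert balls and the Blaschke volume in terms of the polar domain. Section \ref{s:comparison} contains the proofs of lemma \ref{l:main}, theorem \ref{t:main} and proposition \ref{p:Funk}. The examples of theorem \ref{t:counter} are built in section \ref{s:plane}.

\section{Hilbert balls and Blaschke volume}\label{s:prelim}

Throughout, $\theta$ is a point of the unit sphere $S^{n-1}$, $d\theta$ is the surface measure, and $\E[f]=\frac1{n\omega_n}\int f\,d\theta$ is the average of $f$. We write $a_+=\max(a,0)$.

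\subsection{The Blaschke--Santal\'o inequality}

Let $L$ be a bounded convex set with non-empty interior and support function $h$. In polar coordinates,
\begin{equation}\label{eq:rad}
\rad(L)^{-n}=\min_{z\in\operatorname{int}L}\E\big[(h(\theta)-z\cdot\theta)^{-n}\big]~.
\end{equation}
The function of $z$ on the right has positive definite Hessian and tends to infinity at $\partial L$. Its unique minimizer is the \emph{Santal\'o point} of $L$. The quantity $\rad$ is homogeneous of degree one and nondecreasing under inclusion.

\begin{CiteThm}[Blaschke, Santal\'o, Petty, see \cite{Sch}]
One has $|L|\leq\omega_n\rad(L)^n$, with equality if and only if $L$ is an ellipsoid.
\end{CiteThm}

\subsection{Hilbert balls}\label{ss:balls}

Given $o\in\Omega$, choose an affine chart in which $\Omega$ is bounded and $o=0$. Let $L$ be the interior of $\Omega^\circ$ and $h$ its support function, so that $\Omega=\{h<1\}$. After dilating the chart we may assume
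\[\rad(L)=1~.\]
The Hilbert distance from the origin is $d^H(0,p)=\frac12\log\frac{1+h(-p)}{1-h(p)}$. For a positive continuous function $t$ on $S^{n-1}$, put
\[\Omega_t=\big\{r\theta\ \big|\ r\geq 0,\ r\,(h(\theta)+t(\theta))\leq1\big\}\subset\Omega~.\]
Solving $d^H(0,p)\leq R$ gives
\begin{equation}\label{eq:ball}
B^H(o,R)=\Omega_t\quad\text{for}\quad t(\theta)=(\coth R-1)\,\frac{h(\theta)+h(-\theta)}2~.
\end{equation}

\subsection{The Blaschke volume}\label{ss:Blaschke}

Consider a smooth proper hypersurface of the cone $\{(X_0,X)\in\R\times\R^n\mid X_0>h(X)\}$ that meets each ray once, transversally. If $\Xi$ is a parametrization, define $g_{ij}$ by $\partial_i\partial_j\Xi\equiv g_{ij}\Xi$ modulo the tangent space. The hypersurface is a \emph{hyperbolic affine sphere} when $g$ is positive definite and
\[\sqrt{\det g}=|\det(\Xi,\partial_1\Xi,\dots,\partial_n\Xi)|~.\]
There is exactly one such hypersurface \cite{CY}. The Blaschke metric is $g$, carried to $\Omega$ by $(X_0,X)\mapsto X/X_0$.

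We recall the classical description of this hypersurface by a Legendre transform (see \cite{Lof}). Let $w$ solve \eqref{eq:MA} on $L$, let $w_0=\max w$, and set
\[\psi(X)=\max_{\xi\in\overline L}\big(X\cdot\xi+w(\xi)\big)~,\qquad X\in\R^n~.\]
On a ball of radius $\mu$ centred at $0$, the solution of \eqref{eq:MA} is
\begin{equation}\label{eq:radial}
\lambda\sqrt{1-|\xi|^2/\mu^2}~,\qquad\text{where }\lambda=\mu^{n/(n+1)}~.
\end{equation}
The maximum principle, applied on balls contained in $L$, gives $w(\xi)\geq\operatorname{dist}(\xi,\partial L)^{n/(n+1)}$. Hence the maximum defining $\psi$ is never attained on $\partial L$. It follows that $-\nabla w:L\to\R^n$ is a diffeomorphism with inverse $\nabla\psi$. Set
\[W(X)=\psi(X)-X\cdot\nabla\psi(X)=w(\nabla\psi(X))~.\]
Then $D^2\psi>0$, and \eqref{eq:MA} becomes
\begin{equation}\label{eq:MApsi}
\det D^2\psi=W^{n+2}~.
\end{equation}

\begin{proposition}\label{p:volume}
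The map $X\mapsto X/\psi(X)$ is a diffeomorphism from $\R^n$ to $\Omega$. It sends the measure $W\,dX$ to $\Vol^B$.
\end{proposition}

\begin{proof}
The function $r\mapsto\psi(r\theta)/r$ has derivative $-W/r^2<0$. Since $\psi(0)=w_0$ and $h\leq\psi\leq h+w_0$, it decreases from $+\infty$ to $h(\theta)$. So the graph $\Xi=(\psi(X),X)$ lies in the cone and meets each ray once. For this graph, $|\det(\Xi,\partial_1\Xi,\dots,\partial_n\Xi)|=W>0$ and $g=D^2\psi/W$. By \eqref{eq:MApsi}, $\sqrt{\det g}=W$. The graph is therefore the affine sphere, and its volume form is $W\,dX$.
\end{proof}

\subsection{Level sets}

Along a ray, $\partial_rW(r\theta)=-r\,\partial_r^2\psi(r\theta)<0$, and $W$ decreases from $w_0$ to $0$. For $0<s<w_0$, define $x(s,\theta)>0$ by
\[W\big(x(s,\theta)\,\theta\big)=s~,\]
and put $x(s,\theta)=0$ for $s\geq w_0$. Let $L_s=\{w\geq s\}$, and let $b(s,\cdot)$ be its support function when $s<w_0$. We set
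\[P(s)=\E[x^n]~,\qquad \ell(s)=|L_s|/\omega_n~,\qquad M(s)=\E[b\,x^{n+1}]~.\]
The set $-\nabla w(L_s)=\{W\geq s\}$ is star-shaped with radial function $x(s,\cdot)$, so
\[|\nabla w(L_s)|=\omega_nP(s)~.\]
Since the maximum of $w$ is nondegenerate, $x=O(\sqrt{w_0-s})$ as $s\to w_0$, and the diameter and inradius of $L_s$ are both comparable to $\sqrt{w_0-s}$. Primes will denote derivatives in $s$.

\begin{lemma}\label{l:identities}
For $0<s<w_0$, we have
\begin{gather}
b(s,\theta)=h(\theta)-\int_0^s\frac{d\sigma}{x(\sigma,\theta)}~,\label{eq:b}\\
\E[x^{n+1}\theta]=0~,\label{eq:centroid}\\
\ell'=s^{n+2}P'~,\qquad -M'=P+(n+1)s^{-n-2}\ell~.\label{eq:M}
\end{gather}
\end{lemma}

\begin{proof}
The point $\xi=\nabla\psi(x\theta)$ lies on $\partial L_s$, and $-\nabla w(\xi)=x\theta$. The outer normal at $\xi$ is thus $\theta$, and $b=\partial_r\psi(x\theta)$. Differentiating $W(x\theta)=s$ gives $-x\,\partial_r^2\psi\;x'=1$, hence $b'=-1/x$. Since $b\to h$ as $s\to 0$, we get \eqref{eq:b}.

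Let $S(s,\theta)\,d\theta$ be the image of the area measure of $\partial L_s$ under its Gauss map. We compute Lebesgue measure on $L$ in the coordinates $(s,\theta)$, first by the coarea formula and then by \eqref{eq:MApsi}:
\[x^{-1}S\,ds\,d\theta=d\xi=s^{n+2}x^{n-1}|x'|\,ds\,d\theta~.\]
This gives $\ell'=s^{n+2}P'$ and $S=-s^{n+2}x^nx'$. The divergence theorem on $L_s$ gives $\E[S\theta]=0$ and $\E[bS]=\ell$. The first relation says that $\E[x^{n+1}\theta]$ is constant, and letting $s\to w_0$ proves \eqref{eq:centroid}. The second one, together with $b'=-1/x$, gives the formula for $M'$.
\end{proof}

\section{Comparison with the ellipsoid}\label{s:comparison}

We keep the normalization $\rad(L)=1$. When $L$ is the unit ball, $\psi=\sqrt{1+|X|^2}$, $W=1/\psi$, and $x$ is equal to
\[x_0(s)=\sqrt{(s^{-2}-1)_+}~.\]
The inequalities of lemma \ref{l:main} amount to $P\leq x_0^n$ on $(0,\infty)$.

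\subsection{Proof of the main lemma}

The statement is invariant under translations of $L$, so we may assume $0\in L$ and use the notation of section \ref{s:prelim}.

Let $z(s)$ be the Santal\'o point of $L_s$, and let $\beta=b-z(s)\cdot\theta>0$. By the implicit function theorem, $z$ is smooth on $(0,w_0)$. By \eqref{eq:centroid}, $M=\E[\beta x^{n+1}]>0$. We can thus define smooth positive functions $A$ and $B$ on $(0,w_0)$ by
\[B=\rad(L_s)=\E[\beta^{-n}]^{-1/n}~,\qquad M=A^{n+1}B~.\]
They satisfy a closed system of differential inequalities.

\begin{proposition}\label{p:system}
We have $A\to0$ as $s\to w_0$, and
\[P\leq A^n~,\qquad -B'\geq\frac1A~,\qquad -A^nA'\leq s^{-n-2}\,\frac{\ell}{B}\leq s^{-n-2}B^{n-1}~.\]
\end{proposition}

\begin{proof}
Consider the probability average $\widehat\E[f]=B^n\,\E[\beta^{-n}f]$ and the function $y=\beta x/B$. Then
\[\widehat\E[y^{n+1}]=A^{n+1}\qquad\text{and}\qquad\widehat\E[y^n]=P~.\]
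Because $z(s)$ is the minimizer in \eqref{eq:rad} for $L_s$, its variation does not contribute to $B'$. Using $b'=-1/x$, we find
\[-B'=B^{n+1}\,\E[\beta^{-n-1}x^{-1}]=\widehat\E[y^{-1}]~.\]
Jensen's inequality now gives $P\leq A^n$ and $-B'\geq1/A$. With \eqref{eq:M}, we deduce
\begin{align*}
-(n+1)A^nA'B&=-M'+A^{n+1}B'\\
&\leq P+(n+1)s^{-n-2}\ell-A^n\ \leq\ (n+1)s^{-n-2}\ell~.
\end{align*}
Moreover $\ell\leq B^n$, by the Blaschke--Santal\'o inequality for $L_s$.

Finally, $\beta$ is at most the diameter of $L_s$ and $B$ is at least its inradius. So $y\to0$ uniformly as $s\to w_0$, and $A\to0$.
\end{proof}

Since $B\leq\rad(L)=1$, integration gives
\begin{equation}\label{eq:integral}
\begin{split}
A(s)^{n+1}&\leq(n+1)\int_s^{w_0}\sigma^{-n-2}B(\sigma)^{n-1}\,d\sigma~,\\
B(s)&\leq1-\int_0^s\frac{d\sigma}{A(\sigma)}~.
\end{split}
\end{equation}
We compare with the functions attached to the radial solutions \eqref{eq:radial}. For $\mu\geq1$ and $\lambda=\mu^{n/(n+1)}$, these are
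\[A_\mu(s)=\frac\lambda\mu\sqrt{(\lambda^2/s^2-1)_+}~,\qquad B_\mu(s)=\mu\sqrt{(1-s^2/\lambda^2)_+}~.\]
On $(0,\lambda)$ they satisfy $-B_\mu'=1/A_\mu$ and $-A_\mu^nA_\mu'=s^{-n-2}B_\mu^{n-1}$, with $B_\mu(0)=\mu$ and $A_\mu(\lambda)=0$.

The set of $\mu\geq1$ such that $B\leq B_\mu$ on $(0,w_0)$ is closed and contains all large $\mu$. Let $\mu$ be its least element. As $B>0$, we have $w_0\leq\lambda$. The first line of \eqref{eq:integral} gives $A\leq A_\mu$, and the second then gives
\[B(s)\leq1-\int_0^s\frac{d\sigma}{A_\mu(\sigma)}=B_\mu(s)-(\mu-1)~,\qquad 0<s<w_0~.\]
Now $B_\mu$ depends continuously on $\mu$ in the uniform norm. If $\mu>1$, we could therefore decrease $\mu$ and keep $B\leq B_\mu$. Hence $\mu=1$. This proves
\[w_0\leq1~,\qquad B\leq B_1~,\qquad P\leq A^n\leq A_1^n=x_0^n~.\]

Suppose that $P=x_0^n$ on $(0,1)$. Then $w_0=1$ and $A=A_1$, so proposition \ref{p:system} yields
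\[B_1^{n-1}=-s^{n+2}A^nA'\leq\ell/B\leq B^{n-1}\leq B_1^{n-1}~.\]
Thus $\ell=B^n$ and every $L_s$ is an ellipsoid. Letting $s\to0$, we see that $L$ is one too. Lemma \ref{l:main} is proved. \qed

\subsection{From level sets to Hilbert balls}

Lemma \ref{l:main} controls the level sets of $W$, which in general are not Hilbert spheres. We pass from the former to the latter one ray at a time, with the following inequality.

\begin{lemma}\label{l:elementary}
For $x\geq0$, $m>0$ and $\kappa\in[0,1]$,
\[\min(x,m)^n\leq\kappa^{n+1}x^n+(n+1)(1-\kappa)\,m^n-n\,m^n\Big(1-\frac mx\Big)_+~,\]
where the last term is $0$ if $x=0$. Equality holds when $\kappa=\min(1,m/x)$.
\end{lemma}

\begin{proof}
If $x\geq m$, the claim reads $(n+1)\kappa m^n\leq\kappa^{n+1}x^n+n\,m^{n+1}/x$. This is the inequality of arithmetic and geometric means, with equality for $\kappa=m/x$. If $x<m$, it reads $(1-\kappa^{n+1})x^n\leq(n+1)(1-\kappa)m^n$. This follows from $1-\kappa^{n+1}\leq(n+1)(1-\kappa)$, with equality for $\kappa=1$.
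\end{proof}

We obtain a statement slightly more general than theorem \ref{t:main}.

\begin{proposition}\label{p:general}
In the setting of section \ref{ss:balls}, suppose that
\[\E[t^{-n}]\leq(\coth R-1)^{-n}~.\]
Then $\Vol^B(\Omega_t)\leq V_n(R)$, and equality implies that $\Omega$ is an ellipsoid.
\end{proposition}

\begin{proof}
Define $m=m(\theta)>0$ by $\psi(m\theta)/m=h(\theta)+t(\theta)$. By proposition \ref{p:volume}, $\Omega_t$ corresponds to the set $\{r\theta\mid 0\leq r\leq m(\theta)\}$. Writing $W=\int_0^\infty\mathbf 1_{\{s<W\}}\,ds$, we get
\begin{equation}\label{eq:layer}
\frac{\Vol^B(\Omega_t)}{\omega_n}=\E\int_0^mW(r\theta)\,n r^{n-1}\,dr=\E\int_0^\infty\min(x,m)^n\,ds~.
\end{equation}
Let $s_1=W(m\theta)$. Then $\psi(m\theta)=s_1+m\,b(s_1,\theta)$, and $x>m$ exactly when $s<s_1$. So \eqref{eq:b} gives
\begin{equation}\label{eq:mt}
m\,t=s_1-m\int_0^{s_1}\frac{ds}x=\int_0^\infty\Big(1-\frac mx\Big)_+ds~.
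\end{equation}

Call \emph{model case} the one where $\Omega$ is the unit ball and $t=\coth R-1$. There $x=x_0$, $m=\sinh R$ and $\Vol^B(\Omega_t)=V_n(R)$. We choose
\[\kappa(s)=\min\big(1,\sinh R/x_0(s)\big)~,\]
with $\kappa(s)=1$ for $s\geq1$. Formula \eqref{eq:mt} in the model case says that
\[\int_0^\infty(1-\kappa)\,ds=\sinh R\,(\coth R-1)=e^{-R}~.\]

Return to the general case. Integrating lemma \ref{l:elementary} in $s$ and using \eqref{eq:mt}, we obtain for each $\theta$
\begin{align*}
\int_0^\infty\min(x,m)^n\,ds&\leq\int_0^\infty\kappa^{n+1}x^n\,ds+(n+1)e^{-R}m^n-n\,t\,m^{n+1}\\
&\leq\int_0^\infty\kappa^{n+1}x^n\,ds+e^{-(n+1)R}\,t^{-n}~.
\end{align*}
In the second line we maximized over $m$, the maximum being at $m=e^{-R}/t$. We now average over $\theta$ and apply \eqref{eq:layer}, lemma \ref{l:main} and the hypothesis on $t$:
\begin{align*}
\frac{\Vol^B(\Omega_t)}{\omega_n}&\leq\int_0^\infty\kappa^{n+1}P\,ds+e^{-(n+1)R}\,\E[t^{-n}]\\
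&\leq\int_0^1\kappa^{n+1}x_0^n\,ds+e^{-(n+1)R}(\coth R-1)^{-n}~.
\end{align*}
The last expression depends only on $n$ and $R$. Every inequality above is an equality in the model case, so this expression equals $V_n(R)/\omega_n$.

If $\Vol^B(\Omega_t)=V_n(R)$, then $P=x_0^n$ on $(0,1)$, because $\kappa>0$ and $P$ is continuous. By lemma \ref{l:main}, $L$ is an ellipsoid, and so is its polar $\overline\Omega$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:main}]
Let $z$ be the Santal\'o point of $L$ and $h_z(\theta)=h(\theta)-z\cdot\theta$. The functions $h$ and $h_z$ have the same even part. By convexity of $u\mapsto u^{-n}$,
\[\E\left[\Big(\frac{h(\theta)+h(-\theta)}2\Big)^{-n}\right]\leq\E[h_z^{-n}]=\rad(L)^{-n}=1~.\]
So proposition \ref{p:general} applies to the function $t$ of \eqref{eq:ball}. This proves the inequality and shows that equality requires an ellipsoid. Conversely, for an ellipsoid both metrics are hyperbolic, and equality holds.
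\end{proof}

\subsection{The Funk volume}

\begin{proof}[Proof of proposition \ref{p:Funk}]
Since $o$ is arbitrary, it is enough to compare the two densities at $o$, in the chart of section \ref{ss:balls}. The density of $\Vol^F$ there is $|L|/\omega_n$. Since $\psi(0)=W(0)=w_0$, proposition \ref{p:volume} shows that the density of $\Vol^B$ is $w_0^{n+1}$.

By \eqref{eq:M}, the functions $M$ and $s^{-n-1}\ell-sP$ have the same derivative. Both tend to $0$ at $w_0$, so they agree. Put
\[G=s^{n+1}M=\ell-s^{n+2}P~,\qquad\text{so that}\qquad -G'=(n+2)s^{n+1}P~.\]
Lemma \ref{l:main} gives $s^{n+2}P\leq s^2$, hence $G(0^+)=|L|/\omega_n$.

From $M=A^{n+1}B$, $P\leq A^n$ and $\ell\leq B^n$, we get
\[s^{n+1}P^{(n+1)/n}\,(G+s^{n+2}P)^{1/n}\leq G~.\]
For fixed $s,G>0$, the left side increases from $0$ to $\infty$ with $P$, with positive derivative. The inequality is thus equivalent to $P\leq\Phi(s,G)$, for a smooth function $\Phi$ on $(0,\infty)^2$ depending only on $n$. Therefore
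\[-G'\leq(n+2)s^{n+1}\Phi(s,G)~.\]

Take $\lambda>w_0$, and let $G_\lambda$ be the function $G$ of the radial solution \eqref{eq:radial}. It satisfies the same relation with equality on $(0,\lambda)$. Moreover $G_\lambda(w_0)>0=G(w_0^-)$ and $G_\lambda(0^+)=\mu^n=\lambda^{n+1}$. The comparison theorem for ordinary differential equations, applied backwards in $s$, gives $G\leq G_\lambda$ on $(0,w_0)$. Letting $s\to0$ and then $\lambda\to w_0$, we conclude that $|L|/\omega_n\leq w_0^{n+1}$, with equality when $L$ is a ball.
\end{proof}

\begin{rmk}
Suppose that the centroid of $\Omega\subset\R^n$ is the origin, that is, $\E[h^{-n-1}\theta]=0$. Then the minimum in \eqref{eq:rad} is attained at $z=0$, and proposition \ref{p:general} applies to $t=(\coth R-1)h$. We obtain
\[\Vol^B(\tanh R\cdot\Omega)\leq V_n(R)~.\]
By proposition \ref{p:Funk}, this strengthens the inequality for Funk balls conjectured in \cite{Fai}.
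\end{rmk}

\section{The dimension $2$ case and the Holmes--Thompson volume}\label{s:plane}

We now prove theorem \ref{t:counter}. The inequality $\Vol^{Bus}\geq\Vol^{HT}$ is the Blaschke--Santal\'o inequality for the symmetric body $D_p$, so only $\Vol^{HT}$ needs attention.

Identify $\R^2$ with $\mathbb C$. Let $\Omega_\eps=\{h<1\}$, where
\[h(re^{i\alpha})=r\,(1+\eps f(\alpha))~,\qquad f(\alpha)=\cos4\alpha~.\]
For small $\eps$, this is a smooth, symmetric, strictly convex domain. Its Hilbert ball $B^H(0,R)$ is $\rho\,\Omega_\eps$, with $\rho=\tanh R$. We split $\Vol^{HT}$ as $\Vol^F+(\Vol^{HT}-\Vol^F)$ and expand both terms to second order in $\eps$. The first decreases and the second increases.

\subsection{The loss of Funk volume}

\begin{lemma}\label{l:loss}
For $\cosh R=3/2$,
\[\Vol^F(\rho\,\Omega_\eps)=V_2(R)-7.2\,\pi\eps^2+O(\eps^3)~.\]
\end{lemma}

\begin{proof}
Let $r_1$ and $r_2$ be the radial functions of $\Omega_\eps$ and of $L=\Omega_\eps^\circ$. Then $r_1=(1+\eps f)^{-1}$. The boundary of $L$ is parametrized by $(1+\eps f+i\eps f')e^{i\alpha}$, which gives $r_2=1+\eps f-\frac12\eps^2f'^2+O(\eps^3)$.

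The set $\Omega_\eps^p$ is the image of $L$ under $\xi\mapsto\xi/(1-p\cdot\xi)$, so its area is $\int_L(1-p\cdot\xi)^{-3}d\xi$. We expand in powers of $p\cdot\xi$. The odd powers vanish by symmetry, and
\[\Vol^F(\rho\,\Omega_\eps)=\sum_{k\geq1}C_k\,\rho^{2k}\iint r_1(\alpha)^{2k}\,r_2(\gamma)^{2k}\cos^{2k-2}(\alpha-\gamma)\,d\alpha\,d\gamma~,\]
with constants $C_k$ independent of $\eps$. Since $\rho<1$, the series and its derivatives in $\eps$ converge geometrically for small $\eps$. At $\eps=0$ its sum is $2\pi((1-\rho^2)^{-1/2}-1)$, so its $k$-th term is then $2\pi a_k\rho^{2k}$, where $a_k=4^{-k}\binom{2k}k$.

Up to $O(\eps^3)$,
\begin{align*}
r_1^{2k}&=1-2k\eps f+k(2k+1)\eps^2f^2~,\\
r_2^{2k}&=1+2k\eps f+k(2k-1)\eps^2f^2-k\eps^2f'^2~.
\end{align*}
The means of $f$, $f^2$ and $f'^2$ are $0$, $\frac12$ and $8$. For the probability measure proportional to $\cos^{2k-2}(\alpha-\gamma)\,d\alpha\,d\gamma$, the mean of $f(\alpha)f(\gamma)$ is
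\[\frac12\binom{2k-2}{k+1}\Big/\binom{2k-2}{k-1}=\frac{(k-1)(k-2)}{2k(k+1)}~.\]
To second order, the $k$-th term is therefore multiplied by
\[1+\eps^2\left(2k^2-8k-\frac{2k(k-1)(k-2)}{k+1}\right)=1-\frac{12k}{k+1}\,\eps^2~.\]
Finally,
\[\sum_{k\geq0}\frac k{k+1}\,a_k\rho^{2k}=\frac1{\sqrt{1-\rho^2}}-\frac2{1+\sqrt{1-\rho^2}}=\frac32-\frac65=\frac3{10}~.\]
The coefficient of $\eps^2$ is thus $-24\pi\cdot\frac3{10}=-7.2\,\pi$.
\end{proof}

\subsection{The gain from symmetrization}

\begin{lemma}\label{l:gain}
For $\cosh R=3/2$,
\[(\Vol^{HT}-\Vol^F)(\rho\,\Omega_\eps)\geq7.27\,\pi\eps^2+O(\eps^3)~.\]
\end{lemma}

\begin{proof}
The ratio $|D_p|/|\Omega_\eps^p|$ of the two densities is a projective invariant. We compute it after moving $p$ to the origin by an automorphism of the unit disc.

Write $p=2a/(1+u)$ with $|a|<1$ and $u=|a|^2$. Thus $a$ is the position of $p$ in the Poincar\'e model. Let $T\in\mathrm{SO}(1,2)$ be the boost sending $0$ to $p$. On the light cone, it acts by
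\[T(1,\zeta)=\frac{|1+\bar a\zeta|^2}{1-u}\,\big(1,\varphi(\zeta)\big)~,\qquad\varphi(\zeta)=\frac{\zeta+a}{1+\bar a\zeta}~,\qquad|\zeta|=1~.\]
The cone over $\Omega_\eps$ is given by $X_0^2-|X|^2>2\eps|X|^2f(\arg X)+O(\eps^2)$, and $T$ preserves the left side. On the unit circle, the gauge of $T^{-1}\Omega_\eps$ is therefore $H=1+\eps f_a+O(\eps^2)$, where
\[f_a(\zeta)=\frac{|1+\bar a\zeta|^4}{(1-u)^2}\operatorname{Re}\varphi(\zeta)^4=\operatorname{Re}\frac{Q(\zeta)}{\zeta^2}~,\qquad Q=\frac{(\zeta+a)^6}{(1-u)^2(1+\bar a\zeta)^2}=\frac{\varphi^6}{\varphi'^2}~.\]
The error term is uniform in $\mathcal C^1$ norm for $p$ in a compact subset of the disc.

Write $Q(\zeta)/\zeta^2=\sum_{j\geq-2}c_j\zeta^j$. For $j\geq3$, the $j$-th harmonic of $f_a$ has amplitude $|c_j|$. Direct differentiation, or Bol's identity, gives
\[Q^{(5)}=720\,\varphi\,\varphi'^3=720\,(1-u)^3\,\frac{\zeta+a}{(1+\bar a\zeta)^7}~.\]
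The coefficients of $1$ and $\zeta^2$ in this function are $120\,c_3$ and $2520\,c_5$. Hence
\[c_3=6a\,(1-u)^3~,\qquad c_5=-2\bar a\,(1-4u)(1-u)^3~.\]

A plane convex body with support function $H$ has area $\frac12\int(H^2-H'^2)\,d\alpha$. At the origin of $T^{-1}\Omega_\eps$, the Funk cotangent ball has support function $H$, and the support function of the Hilbert cotangent ball is the even part of $H$. Consequently,
\begin{align*}
\frac{|D_p|}{|\Omega_\eps^p|}-1&=\frac{\eps^2}2\sum_{j\geq3\text{ odd}}(j^2-1)|c_j|^2+O(\eps^3)\\
&\geq\eps^2\big(4|c_3|^2+12|c_5|^2\big)+O(\eps^3)\\
&=192\,\eps^2\,u(1-u)^6(1-2u+4u^2)+O(\eps^3)~.
\end{align*}

It remains to integrate against $\Vol^F$ over $\rho\,\Omega_\eps$. Up to $O(\eps^3)$, we may integrate against hyperbolic area over the hyperbolic disc of radius $R$. In the variable $u$, this measure is $4\pi(1-u)^{-2}du$, and the disc is $u\leq\tanh^2(R/2)=1/5$. The lower bound becomes $768\pi I\eps^2+O(\eps^3)$, where
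\begin{align*}
I&=\int_0^{1/5}u(1-u)^4(1-2u+4u^2)\,du\\
&=\left[\frac{u^2}2-2u^3+\frac{9u^4}2-\frac{32u^5}5+\frac{11u^6}2-\frac{18u^7}7+\frac{u^8}2\right]_0^{1/5}>0.00947~.
\end{align*}
Since $768\times0.00947>7.27$, the lemma follows.
\end{proof}

Adding lemmas \ref{l:loss} and \ref{l:gain}, we obtain
\[\Vol^{HT}\big(B^H(0,R)\big)\geq V_2(R)+0.07\,\pi\eps^2+O(\eps^3)~.\]
For small $\eps\neq0$ this exceeds $V_2(R)$, which proves theorem \ref{t:counter}.

\end{document}
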